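\documentclass[11pt]{article}

\usepackage{amsthm, amsmath, amssymb}
\usepackage{fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conj}[theorem]{Conjecture}

\newcommand{\ad}{\overline d}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}

\title{The Extremal Number of Nested Cycles without Crossings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that a linear number of edges forces any fixed number of nested
cycles without geometric crossings. Let $f_k(n)$ be the largest number of
edges in an $n$-vertex graph without $k$ such cycles. For all $k\ge2$ and
$n\ge2\cdot3^k$, we prove that
\[
   f_k(n)=e^{\Theta(k)}n.
\]
The case $k=2$ is a problem of Erd\H{o}s from 1975, solved by Gil
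Fern\'andez, Kim, Kim and Liu. For $k\ge3$, our bound removes all the
logarithmic factors from the estimate
$O_k\bigl(n(\log n)^{k-1}(\log\log n)^{k-3}\bigr)$ of Xu, Zeng and Zhang.
The proof uses local expansion and a robust form of BFS localisation to find
a dense subgraph in which polynomially many prescribed pairs of vertices can
be joined by short disjoint paths.
\end{abstract}

\section{Introduction}

The extremal problem for nested cycles goes back to Erd\H{o}s~\cite{Erd}.
Cycles $C_1,\ldots,C_k$ in a graph are \emph{nested} if they are pairwise
edge-disjoint and $V(C_1)\subseteq\cdots\subseteq V(C_k)$. They have
\emph{no geometric crossings} if, for each $i<k$, the vertices of $C_i$
appear on $C_{i+1}$ in the same cyclic order as on $C_i$. We call a sequence
of $k$ nested cycles with no geometric crossings a \emph{$k$-nest}, and write
$f_k(n)$ for the largest number of edges in an $n$-vertex graph containing no
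$k$-nest.

When crossings are allowed, linearly many edges are known to suffice.
Bollob\'as~\cite{Bol} proved this for two cycles, and Chen, Erd\H{o}s and
Staton~\cite{CES} proved it for any fixed number. They do not suffice if the
cycles must have the same vertex set: the construction of Pyber, R\"odl and
Szemer\'edi~\cite{PRS} then gives a lower bound of $\Omega(n\log\log n)$,
while Chakraborti, Janzer, Methuku and Montgomery~\cite{CJMM} obtained an
upper bound of $n(\log n)^{O(1)}$.

Forbidding crossings creates a different obstacle. To pass from $C_i$ to
$C_{i+1}$, one has to join the ends of every edge of $C_i$ by a new path, and
these paths must be internally disjoint. A graph of given average degree can
have arbitrarily large girth, so the number of prescribed pairs is unbounded
and the classical linkage theorems do not apply. Erd\H{o}s~\cite{Erd} asked
for the order of $f_2(n)$ in 1975. This was settled only in 2022, when Gil
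Fern\'andez, Kim, Kim and Liu~\cite{GKKL} used sublinear expanders to prove
that $f_2(n)=O(n)$.

Their work left open whether $f_k(n)=O_k(n)$ for every $k$, and even for
$k=3$. Xu, Zeng and Zhang~\cite{XZZ} recently came within a polylogarithmic
factor. To our knowledge, the best bounds for fixed $k\ge3$ were therefore
\[
   \Omega(n)\le f_k(n)\le
   O_k\bigl(n(\log n)^{k-1}(\log\log n)^{k-3}\bigr).
\]
We prove the linear bound for all $k$. We also show that the constant grows
exponentially with $k$.

\begin{theorem}\label{thm:main}
There is an absolute constant $K$ such that, for every $k\ge2$ and every
$n\ge2\cdot3^k$,
\[
   3^{k-1}n\le f_k(n)\le K^kn.
\]
Moreover, every $n$-vertex graph of average degree at least $K^k$ contains a
$k$-nest on at most $(K\log^3n)^k$ vertices.
\end{theorem}

From the work of L.~Wang and X.~Wang~\cite{WW} on the
size--Ramsey number of even cycles, we take the idea that if
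the small vertex sets of a host graph are sparse, then all of its subgraphs
of large minimum degree expand. Our localisation step resembles theirs, in
which a breadth-first search (BFS) confines
a dense subgraph to two consecutive levels, which leaves the earlier levels
free to supply connecting paths. In our problem the host cannot be chosen at
random, and one BFS tree cannot supply many disjoint paths. However, vertex
sets are automatically sparse below the order of a smallest dense subgraph.
We run a search into such a subgraph from the outside, admitting a vertex to
a level only if it has many neighbours in the previous level. Two consecutive
levels then contain a dense graph $F$ in which any $|F|^{1/10}$ vertices can
be joined, in any cyclic order, by short disjoint paths. By induction, $F$
contains a small $(k-1)$-nest, and joining the vertices of its last cycle
gives a $k$-nest. This argument alone yields $f_k(n)\le k^{O(k)}n$. To obtain
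an exponential constant, we treat graphs with at most $e^{k^{3/2}}$ vertices
separately, building all $k$ cycles in a single locally sparse host.

\smallskip
Section~\ref{sec:host} contains the construction of this host and the
localisation lemma. In Section~\ref{sec:tools}, we use them to join
prescribed vertices by disjoint paths. Theorem~\ref{thm:main} is deduced in
Section~\ref{sec:main-proof}, and Section~\ref{sec:conclusion} poses two
further problems.

\section{Local sparsity and BFS localisation}\label{sec:host}

We write $|G|$ for the number of vertices of a graph $G$ and $\ad(G)$ for its
average degree. For $X\subseteq V(G)$, let $e_G(X)$ be the number of edges
inside $X$, and let $\Gamma_G(X)$ be the set of all vertices with a neighbour
in $X$. Note that $\Gamma_G(X)$ may meet $X$. Subscripts are dropped when the
graph is clear. Logarithms without a base are natural.

A graph is \emph{$(s,a)$-sparse} if $e(Y)\le a|Y|$ for every vertex set $Y$
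with $|Y|\le s$. The passage from sparsity to expansion takes the following
form; compare~\cite{Kri} and~\cite[Lemma~2.1]{WW}.

\begin{lemma}\label{lem:sparse}
Let $H$ be $(s,a)$-sparse, and let $X,T\subseteq V(H)$. If every vertex of
$X$ has at least $b$ neighbours in $T$, then
\[
   \bigl|X\cup(\Gamma(X)\cap T)\bigr|\ge\min\Bigl\{s,\frac{b|X|}{2a}\Bigr\}.
\]
\end{lemma}

\begin{proof}
The set $Y=X\cup(\Gamma(X)\cap T)$ spans at least $b|X|/2$ edges. If
$|Y|\le s$, then it spans at most $a|Y|$ edges.
\end{proof}

The next lemma supplies the host for graphs with few vertices. We begin by
maximising a normalised density, as in the work of Koml\'os and
Szemer\'edi~\cite{KS} and Tomon~\cite{Tom}. We then delete vertices until no
small set can push two large nearby sets far apart.

\begin{lemma}\label{lem:host}
Let $k$ be sufficiently large, and let $G$ be a graph with
$|G|\le e^{k^{3/2}}$ and $\ad(G)\ge e^{200k}$. Then there are a real number
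$g$ with $1/2\le g\le\sqrt k/200$ and a subgraph $H\subseteq G$ with at least
one edge such that, for
\[
   N=e^{200gk},\qquad \lambda=e^{k/g},\qquad r=\lceil400g^2\rceil,
\]
we have $N\le|G|$ and the following hold.
\begin{enumerate}[(1)]
\item\label{item:exp}
$|X\cup\Gamma_H(X)|\ge\min\{N^{0.9},\lambda|X|/4\}$ for every
$X\subseteq V(H)$.
\item\label{item:robust}
Let $A,B,W\subseteq V(H)$ be pairwise disjoint, with
$|W|\le\sqrt N\le\min\{|A|,|B|\}$. If $\dist_H(x,y)\le2r+1$ for all $x\in A$
and $y\in B$, then $H-W$ contains a path from $A$ to $B$ of length at most
$6r+1$.
\end{enumerate}
\end{lemma}

The bounds on $g$ imply the following estimates, which we use both in the
proof and later:
\begin{equation}\label{eq:parameters}
   e^{200\sqrt k}\le\lambda\le N^{1/50}
   \qquad\text{and}\qquad
   \lambda^{r/2}\ge N.
\end{equation}

\begin{proof}
Put $d=e^{200k}$, and let $g(X)=\log|X|/\log d$ for nonempty
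$X\subseteq V(G)$. Choose $X_0$ to maximise
\[
   \ad(G[X])\cdot d^{1/(2+2g(X))}.
\]
Set $H_0=G[X_0]$ and $g=g(X_0)$, so that $N=|H_0|$. The second factor above
lies between $1$ and $\sqrt d$, and hence $\ad(H_0)\ge\sqrt d$. It follows
that $1/2\le g\le\sqrt k/200$. Let $\delta=\ad(H_0)/2$. Deleting a vertex of
degree less than $\delta$ would increase both factors, so $H_0$ has minimum
degree at least $\delta$.

If $X\subseteq X_0$ is nonempty and $|X|\le N^{0.9}$, then $g(X)\le0.9g$.
Since $g\ge1/2$,
\[
   \frac1{2+1.8g}-\frac1{2+2g}\ge\frac{0.2g}{(6g)^2}\ge\frac1{200g}.
\]
The choice of $X_0$ thus gives
$\ad(H_0[X])\le\ad(H_0)d^{-1/(200g)}=2\delta/\lambda$. In other words, $H_0$
is $(N^{0.9},\delta/\lambda)$-sparse. By Lemma~\ref{lem:sparse}, every
induced subgraph of $H_0$ with minimum degree at least $\delta/2$
satisfies~\ref{item:exp}.

Start with $H=H_0$. As long as some triple $(A,B,W)$
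violates~\ref{item:robust}, delete $W$, and then repeatedly delete vertices of
degree less than $\delta/2$. Call this a \emph{round}. Every round begins
with a graph satisfying~\ref{item:exp}.

Consider one round, and let $A_j$ be the set of vertices within distance $j$
of $A$ in $H-W$. By~\ref{item:exp} and the inequality
$|W|\le\sqrt N\le|A_j|$,
\[
   |A_{j+1}|\ge\min\{N^{0.9},\lambda|A_j|/4\}-|W|
   \ge\min\{N^{0.9}/2,\sqrt\lambda\,|A_j|\}.
\]
Hence $|A_r|\ge N^{0.9}/2$ by~\eqref{eq:parameters}. The set $B_r$, defined
in the same way, satisfies the same bound. Every pair in $A_r\times B_r$ is
at distance at most $4r+1$ in $H$. No such pair is at distance at most $4r+1$
in $H-W$, since $A$ and $B$ are at distance more than $6r+1$ there. Thus the
number of ordered pairs of vertices at distance at most $4r+1$ falls by at
least $N^{1.8}/4$ in each round. There are therefore at most $4N^{0.2}$
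rounds.

Let $t=\lceil4N^{0.7}\rceil$. In total, the sets $W$ contain at most $t$
vertices. Suppose that at some moment exactly $t$ vertices have been deleted
for having small degree. Each of them has more than $\delta/2$ neighbours
among the vertices deleted before it. The deleted vertices then form a set of
size at most $2t\le N^{0.9}$ spanning more than $t\delta/2>2t\delta/\lambda$
edges, contrary to sparsity. Hence at most $2t<N$ vertices are ever deleted.
The final graph $H$ is nonempty, has minimum degree at least $\delta/2$, and
satisfies~\ref{item:exp} and~\ref{item:robust}.
\end{proof}

We now turn to localisation. The use of two consecutive BFS levels follows
Verstra\"ete~\cite{Ver} and resembles~\cite[Lemma~2.2]{WW}, but here each vertex has
many parents. Conclusion~\ref{item:parents} below is in the spirit of a
partition theorem of K\"uhn and Osthus~\cite{KO}, and the parameter $m$ is a
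version of the crux introduced in~\cite{Crux}. The essential point is that
the dense set $S$ is no larger than the scale up to which $H$ is sparse.

\begin{lemma}\label{lem:localisation}
Let $b\ge a\ge2$, and let $H$ be a graph of minimum degree at least $400b$.
Then there are an integer $m$ with $a<m\le|H|$ and disjoint sets
$S,T\subseteq V(H)$ such that:
\begin{enumerate}[(1)]
\item\label{item:sparse} $H$ is $(2m,3a)$-sparse.
\item\label{item:dense} $1\le|S|\le2m$ and $\ad(H[S])\ge a/8$.
\item\label{item:parents} Every vertex of $S\cup T$ has at least $b$
neighbours in $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U_0$ be a smallest nonempty vertex set with $e(U_0)\ge a|U_0|$, and put
$m=|U_0|$. Then $m\ge2a+1\ge5$, and $e(X)\le a|X|$ whenever $|X|<m$. If
$m\le|X|\le2m$, then averaging over the subsets of $X$ of size $m-1$ gives
\[
   e(X)\le a(m-1)\frac{|X|(|X|-1)}{(m-1)(m-2)}\le3a|X|.
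\]
This proves~\ref{item:sparse}.

Starting from $U_0$, repeatedly add a vertex with at least $200b$ neighbours
in the current set. After $m$ additions we would have $2m$ vertices spanning
at least $200bm>6am$ edges, which is impossible. The process therefore stops
at a set $U$ with $|U|<2m$ and $am\le e(U)\le6am$. Define the levels
\begin{align*}
   L_0&=V(H)\setminus U,\\
   L_1&=\{v\in U: v\text{ has at least $200b$ neighbours in }L_0\},\\
   L_2&=\{v\in U\setminus L_1: v\text{ has at least $3b$ neighbours in }L_1\}.
\end{align*}
Since the process has stopped, every vertex of $L_0$ has at least $200b$
neighbours in $L_0$.

Call an edge \emph{useful} if it has one end in $L_1$ and the other in
$L_1\cup L_2$. Every vertex of $U\setminus L_1$ has at least $200b$
neighbours in $U$, so
\[
   |U\setminus L_1|\le\frac{2e(U)}{200b}\le\frac{3am}{50b}.
\]
An edge of $H[U]$ that is not useful either lies inside $U\setminus L_1$ or
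joins $L_1$ to $U\setminus(L_1\cup L_2)$. The number of such edges is at most
$(3a+3b)|U\setminus L_1|\le am/2$. Hence at least $am/2$ edges are useful.

Let $R$ contain each vertex of $L_1$ independently with probability $1/2$,
and put
\[
   T=L_0\cup R,\qquad
   S=(L_1\setminus R)\cup
     \{v\in L_2:v\text{ has at least $b$ neighbours in }R\}.
\]
These sets are disjoint and satisfy~\ref{item:parents}. An edge inside $L_1$
lies in $S$ with probability $1/4$. Now consider an edge $uv$ with $u\in L_1$
and $v\in L_2$. The vertex $v$ has at least $3b-1\ge2b$ other neighbours in
$L_1$. With probability at least $1/2$, at least half of them belong to $R$,
and this event is independent of whether $u\in R$. Thus $uv$ lies in $S$ with
probability at least $1/4$. For some choice of $R$ we have $e(S)\ge am/8$.
As $S\subseteq U$, this gives~\ref{item:dense}.
\end{proof}

\section{Tools for joining prescribed vertices}\label{sec:tools}

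We join two vertices by growing a tree from each of them and then connecting
the trees. The trees are grown by the method of Friedman and
Pippenger~\cite{FP}. We also use the known fact that their leaves can be
removed again; see Montgomery~\cite{Mon} and Dragani\'c, Krivelevich and
Nenadov~\cite{DKN}. We include the short proof in the form that we need.

Fix a graph $H$, a positive integer $\Delta$ and a real number $M\ge1$. For
$U\subseteq V(H)$ and $c\colon V(H)\to\{0,\ldots,\Delta\}$, call the pair
$(U,c)$ \emph{extendable} if
\[
   |\Gamma(X)\setminus U|\ge c(X):=\sum_{x\in X}c(x)
   \qquad\text{whenever }|X|\le2M.
\]
Here $U$ records the vertices already used, and $c(x)$ is the number of
children that $x$ may still receive. Decreasing values of $c$ preserves
extendability. We write $\one_v$ and $\one_X$ for indicator functions.

\begin{lemma}\label{lem:trees}
Suppose that $|\Gamma(X)|\ge(\Delta+1)|X|$ for all $X\subseteq V(H)$ with
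$|X|\le2M$, and let $(U,c)$ be extendable.
\begin{enumerate}[(1)]
\item\label{item:grow} If $|U|\le M$ and $c(v)\ge1$, then $v$ has a neighbour
$u\notin U$ such that $(U\cup\{u\},c-\one_v)$ is extendable.
\item\label{item:prune} If $u\in U$ is adjacent to $v$ and $c(v)<\Delta$, then
$(U\setminus\{u\},c+\one_v)$ is extendable.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma(X)=|\Gamma(X)\setminus U|-c(X)$. This function is submodular.
For~\ref{item:grow}, call $X$ \emph{tight} if $|X|\le2M$ and $\sigma(X)=0$. A
tight set satisfies $0=\sigma(X)\ge|X|-|U|$, so it has size at most $M$. By
submodularity and extendability, the union of two tight sets is therefore
tight. Let $X$ be the union of all tight sets avoiding $v$. Since
$\sigma(X)=0$ and $\sigma(X\cup\{v\})\ge0$, the vertex $v$ has a neighbour
$u\notin U\cup\Gamma(X)$. Passing to $(U\cup\{u\},c-\one_v)$ lowers
$\sigma(Y)$ only if $u\in\Gamma(Y)$ and $v\notin Y$, and then only by one. No
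such $Y$ is tight, which proves~\ref{item:grow}.

The change in~\ref{item:prune} lowers no value of $\sigma$, because $v\in Y$
implies $u\in\Gamma(Y)$.
\end{proof}

In graphs with many vertices, we connect the trees using the following
theorem of Koml\'os and Szemer\'edi. It is the case of
\cite[Theorem~2.2]{LM} in which the size parameter equals $1$.

\begin{lemma}[\cite{KS}]\label{lem:KS}
There is an absolute constant $\varepsilon>0$ such that every graph $G$ has a
subgraph $H$ of minimum degree at least $\ad(G)/4$ in which
\begin{equation}\label{eq:expander}
   |\Gamma_H(X)\setminus X|\ge\frac{\varepsilon|X|}{\log^2(15|X|)}
   \qquad\text{whenever }1\le|X|\le|H|/2.
\end{equation}
\end{lemma}

Our trees may be much smaller than the paths between them, so one path could
block a whole tree. To prevent this, we choose the paths at random from
well-spread distributions. We obtain these from the duality between random
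paths and vertex weights that underlies discrete extremal length~\cite{Duf}.
The weighted BFS below plays the role of the isoperimetric criteria for
transience~\cite{Tho}. The \emph{weight} of a path or walk is the sum of the
weights of its vertices.

\begin{lemma}\label{lem:weighted}
There is an absolute constant $K_0$ with the following property. Let $H$
satisfy~\eqref{eq:expander}, and let $w\colon V(H)\to[0,\infty)$ satisfy
$\sum_vw(v)^2\le1$. Let $X,Y\subseteq V(H)$ be disjoint, with $|X|\ge K_0$ and
$|Y|\le|X|^{2/3}$. Then more than $|H|/2$ vertices can be reached from $X$ by
a path in $H-Y$ of length at most $K_0\log^3|H|$ whose weight, excluding its
first vertex, is at most $|X|^{-1/4}$.
\end{lemma}

\begin{proof}
Put $X_0=X$. As long as $x_j=|X_j|$ is at most $|H|/2$, define
\[
   X_{j+1}=X_j\cup\{v\in\Gamma(X_j)\setminus Y:w(v)\le x_j^{-1/3}\}.
\]
At most $x_j^{2/3}$ vertices have weight greater than $x_j^{-1/3}$, and
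$|Y|\le x_j^{2/3}$. For large $K_0$, it follows from~\eqref{eq:expander} that
\[
   x_{j+1}\ge x_j+\frac{\varepsilon x_j}{\log^2(15x_j)}-2x_j^{2/3}
   \ge x_j\left(1+\frac{\varepsilon}{2\log^2(15x_j)}\right).
\]
Hence, for every $x\ge x_0$, only $O(\log^2x)$ indices $j$ satisfy
$x\le x_j<2x$. The search therefore passes $|H|/2$ vertices within
$O(\log^3|H|)$ steps. Every vertex found is reached from $X$ by a path using
at most one vertex from each set $X_{j+1}\setminus X_j$. Excluding its first
vertex, this path has weight at most
\[
   \sum_jx_j^{-1/3}
   \le\sum_{i\ge0}O\bigl(\log^2(2^ix_0)\bigr)(2^ix_0)^{-1/3}
   \le x_0^{-1/4},
\]
provided that $K_0$ is large enough.
\end{proof}

We can now prove the main linking statement. The graph $J$ in it records the
pairs to be joined, and need not be a subgraph of $G$.

\begin{lemma}\label{lem:linking}
For every integer $\Delta\ge2$ there is $K_1$ such that the following holds
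for all $d\ge K_1$. Every $n$-vertex graph $G$ with $\ad(G)\ge K_1d$ has a
subgraph $F$ with $\ad(F)\ge d$ and the following property.

Let $J$ be any graph of maximum degree at most $\Delta$ with
$V(J)\subseteq V(F)$ and $|J|\le|F|^{1/10}$. Then $G$ contains paths $Q_e$,
for $e\in E(J)$, such that $Q_e$ joins the ends of $e$ and has length between
$2$ and $K_1\log^3n$, and the interiors of these paths are disjoint from one
another and from $V(J)$.
\end{lemma}

\begin{proof}
Put $a=8d$ and $b=6(\Delta+2)a$. Let $H\subseteq G$ be given by
Lemma~\ref{lem:KS}. For large $K_1$, its minimum degree is at least $400b$.
Take $m$, $S$ and $T$ from Lemma~\ref{lem:localisation}, and set $F=H[S]$.
Then $\ad(F)\ge d$ and $|F|\le2m$. Since $m>K_1$, we may assume that $m$ is
large in terms of $\Delta$.

Fix $J$, so that $|J|\le(2m)^{1/10}$. Let $h=\lfloor\frac13\log_2m\rfloor$ and
$x=2^h$. Thus $m^{1/3}/2<x\le m^{1/3}$.

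\begin{claim}\label{claim:trees}
The graph $H[T]$ contains pairwise disjoint complete binary trees $T_{e,u}$ of
depth $2h$, one for each $e\in E(J)$ and each end $u$ of $e$, such that the
root of $T_{e,u}$ is adjacent to $u$.
\end{claim}

\begin{proof}
Let $M=m/(\Delta+2)$, and consider $X\subseteq V(J)\cup T$ with $|X|\le2M$. By
Lemma~\ref{lem:sparse} and conclusions~\ref{item:sparse}
and~\ref{item:parents} of Lemma~\ref{lem:localisation},
\[
   |\Gamma_H(X)\cap T|\ge\min\{2m,(\Delta+2)|X|\}-|X|=(\Delta+1)|X|.
\]
Thus Lemma~\ref{lem:trees} applies to $H[V(J)\cup T]$, and the pair with
$U=V(J)$ and $c\equiv\Delta$ is extendable in this graph. Together with
$V(J)$, the required trees have at most $|J|(1+2\Delta x^2)\le M$ vertices. No
vertex needs more than $\Delta$ children. We can therefore build the trees
one vertex at a time by Lemma~\ref{lem:trees}\ref{item:grow}.
\end{proof}

Let $Y$ consist of $V(J)$ and all vertices of depth less than $h$ in these
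trees. Since $\frac1{10}+\frac13<\frac49$ and $m$ is large,
\[
   |Y|\le|J|(1+\Delta x)\le(x^2/2)^{2/3}.
\]
For $e=uv\in E(J)$, an \emph{$e$-route} is a path in $H-Y$ of length at most
$2h+2K_0\log^3n$ from a vertex of depth $h$ in $T_{e,u}$ to a vertex of depth
$h$ in $T_{e,v}$.

\begin{claim}\label{claim:light}
For every $e\in E(J)$ and every $w\colon V(H)\to[0,\infty)$ with
$\sum_zw(z)^2\le1$, there is an $e$-route of weight at most $20/\sqrt x$.
\end{claim}

\begin{proof}
Let $u$ be an end of $e$. Choose a leaf of $T_{e,u}$ uniformly at random, and
consider the tree path to it from its ancestor of depth $h$. By the
Cauchy--Schwarz inequality, the $2^i$ vertices of depth $i$ have total weight
at most $2^{i/2}$. The expected weight of the path is thus at most
$\sum_{i\ge h}2^{-i/2}\le4/\sqrt x$. Hence, for a set $X$ of at least $x^2/2$
leaves, this path has weight at most $8/\sqrt x$.

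Apply Lemma~\ref{lem:weighted} to $X$ and $Y$, noting that
$|X|^{-1/4}\le2/\sqrt x$. We find that more than $|H|/2$ vertices can be
reached from depth $h$ of $T_{e,u}$ by a walk in $H-Y$ of length at most
$h+K_0\log^3n$ and weight at most $10/\sqrt x$. The same holds for the other
end of $e$, so some vertex is reached from both trees. The union of the two
walks contains the required route.
\end{proof}

For a probability distribution on the $e$-routes, let $p_e(z)$ be the
probability that the random route contains $z$. Choose the distribution to
minimise the Euclidean norm $\|p_e\|$, which is positive. For any $e$-route
$P$ and any $0\le t\le1$, the vector $(1-t)p_e+t\one_{V(P)}$ also arises from
a distribution. Differentiating its squared norm at $t=0$ gives
\[
   \sum_{z\in V(P)}p_e(z)\ge\|p_e\|^2.
\]
Taking for $P$ the route from Claim~\ref{claim:light} with $w=p_e/\|p_e\|$,
we obtain $\|p_e\|\le20/\sqrt x$.

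Now sample an $e$-route for each $e\in E(J)$ independently from these
distributions. The routes of two distinct edges $e$ and $e'$ meet with
probability at most
\[
   \sum_zp_e(z)p_{e'}(z)\le\|p_e\|\,\|p_{e'}\|\le\frac{400}{x}.
\]
There are at most $\Delta^2(2m)^{1/5}$ pairs of edges, while $x>m^{1/3}/2$.
So with positive probability all the routes are disjoint. For $e=uv$, extend
the chosen route through the vertices of depth less than $h$ in $T_{e,u}$ and
$T_{e,v}$, and then to $u$ and $v$. The added inner vertices lie in $Y$ and
belong to these two trees only, so the resulting paths $Q_e$ are disjoint as
required. Each has length at least $2$ and at most
$4h+2+2K_0\log^3n\le K_1\log^3n$.
\end{proof}

We shall build nests using the following observation. Let $C_1,\ldots,C_j$ be
a $j$-nest. Replace each edge of $C_j$ by a path of length at least two with
the same ends, where the interiors of the paths are disjoint from one another
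and from $V(C_j)$. The resulting cycle $C_{j+1}$ visits $V(C_j)$ in the
original order, and each of its edges has an end outside $V(C_j)$. Hence
$C_1,\ldots,C_{j+1}$ is a $(j+1)$-nest.

In the host from Lemma~\ref{lem:host}, the rate of expansion is much larger
than the length of a connecting path. This lets us preserve extendability
after each connection, and so build the entire nest without passing to
further subgraphs.

\begin{lemma}\label{lem:small}
Let $k$ be sufficiently large, and let $G$ be a graph with
$n\le e^{k^{3/2}}$ vertices and $\ad(G)\ge e^{200k}$. Then $G$ contains a
$k$-nest $C_1,\ldots,C_k$ such that $|C_k|\le n^{1/10}$ and
$|C_j|\le(4000\log^2n)^j$ for every $j\le k$.
\end{lemma}

\begin{proof}
Take $H$, $g$, $N$, $\lambda$ and $r$ from Lemma~\ref{lem:host}. We work in
$H$ throughout. Put
\[
   L=8r+2,\qquad \Delta=\lceil\sqrt\lambda\,\rceil,\qquad M=N^{0.6}.
\]
Since $1/2\le g\le\sqrt k/200$, we have $L\le4000g^2\le\min\{k,e^{20g}\}$. In
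particular, $L^k\le N^{1/10}$. By~\eqref{eq:parameters}, we also have
$\Delta>2k$ and $\lambda/4\ge\Delta+L+2$. Lemma~\ref{lem:host}\ref{item:exp}
therefore gives
\begin{equation}\label{eq:slack}
   |\Gamma(X)|\ge(\Delta+L+1)|X|\qquad\text{whenever }|X|\le3M.
\end{equation}

\begin{claim}\label{claim:detour}
Let $(U,c)$ be extendable, with $|U|\le N^{1/10}$ and $c=\Delta$ outside $U$.
Let $uv$ be an edge of $H[U]$ with $c(u),c(v)\ge1$. Then there is a
$u$--$v$ path $Q$ of length between $2$ and $L-1$, with interior $I$ disjoint
from $U$, such that $(U\cup I,c-\one_{V(Q)})$ is extendable.
\end{claim}

\begin{proof}
We first mark the vertices that the connecting path should avoid. Let $X^*$
be a largest set, possibly empty, such that
\[
   |X^*|\le3M\qquad\text{and}\qquad
   |\Gamma(X^*)\setminus U|\le(\Delta+L)|X^*|.
\]
By~\eqref{eq:slack}, we have $|X^*|\le|U|\le M$. Put $W=U\cup\Gamma(X^*)$, so
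that $|W|\le(\Delta+L+1)|U|\le\sqrt N$. By the maximality of $X^*$, every
nonempty set $X'$ disjoint from $X^*$ with $|X'|\le2M$ satisfies
\begin{equation}\label{eq:outside}
   |\Gamma(X')\setminus W|>(\Delta+L)|X'|.
\end{equation}

Use Lemma~\ref{lem:trees}\ref{item:grow} to grow disjoint trees $T_u$ and
$T_v$, rooted at $u$ and $v$, each with $\lceil2\sqrt N\rceil$ new vertices
outside $U$. Give each root one child and every other vertex at most $\Delta$
children. By~\eqref{eq:parameters}, we have
$\Delta^{r-1}\ge N/\sqrt\lambda\ge\lceil2\sqrt N\rceil$, so both trees can be
given depth at most $r$. Fewer than $M$ vertices are in use at any time.

The sets $A=V(T_u)\setminus W$ and $B=V(T_v)\setminus W$ each have at least
$\sqrt N$ vertices. Since $uv$ is an edge, every vertex of $A$ is within
distance $2r+1$ of every vertex of $B$. Let $P$ be a shortest path from $A$
to $B$ in $H-W$. By Lemma~\ref{lem:host}\ref{item:robust}, it has length at
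most $6r+1$. Its interior avoids $A\cup B\cup W$, and hence both trees.
Extend $P$ along the trees to a $u$--$v$ path $Q$. This path has length
between $2$ and $8r+1=L-1$, and its interior $I$ avoids $U$.

Put $c'=c-\one_{V(Q)}$ and $I_0=I\cap(V(T_u)\cup V(T_v))$. Remove the tree
vertices outside $Q$ one leaf at a time, using
Lemma~\ref{lem:trees}\ref{item:prune}. Each remaining tree vertex has at most
one child, so $(U\cup I_0,c')$ is extendable. It remains to add
$I\setminus I_0$, which is disjoint from $W$.

Let $|X|\le2M$, and write $X_1=X\cap X^*$ and $X'=X\setminus X^*$. Since
$\Gamma(X_1)\subseteq W$,
\[
   |\Gamma(X_1)\setminus(U\cup I)|
   =|\Gamma(X_1)\setminus(U\cup I_0)|\ge c'(X_1).
\]
Moreover, \eqref{eq:outside} and $|I|\le L$ give
\[
   |\Gamma(X')\setminus(W\cup I)|\ge\Delta|X'|\ge c'(X'),
\]
which is also true if $X'$ is empty. The first of these two sets of
neighbours lies inside $W$ and the second lies outside it. Adding the
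inequalities gives $|\Gamma(X)\setminus(U\cup I)|\ge c'(X)$.
\end{proof}

Choose an edge $uv$ of $H$, and start with $U=\{u,v\}$ and $c\equiv\Delta$.
This pair is extendable by~\eqref{eq:slack}. Claim~\ref{claim:detour} gives a
path which, together with $uv$, forms a cycle $C_1$ of length at most $L$.
Given $C_j$ with $j<k$, apply the claim to each of its edges in turn,
updating $(U,c)$ each time. The new paths form a cycle $C_{j+1}$ with
$|C_{j+1}|\le L|C_j|$.

The hypotheses of the claim hold throughout. Indeed,
$|U|\le L^k\le N^{1/10}$, and each vertex lies on at most $2k-1$ of the
paths, so its value of $c$ stays positive. We obtain a $k$-nest with
$|C_j|\le L^j$ for all $j$. The stated bounds follow from $N\le n$ and
$g\le\log n$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main-proof}

We begin with the lower bound. Let $C_1,\ldots,C_k$ be a $k$-nest in a
bipartite graph. The vertices of $C_j$ divide $C_{j+1}$ into $|C_j|$ arcs,
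each joining the ends of an edge of $C_j$. Each arc has odd length and is
different from that edge, so it has length at least three. Hence
$|C_k|\ge4\cdot3^{k-1}$. For $a=2\cdot3^{k-1}-1$, every cycle in $K_{a,n-a}$
has length at most $2a<4\cdot3^{k-1}$, so this graph has no $k$-nest. Since
$k\ge2$ and $n\ge3a$,
\[
   f_k(n)\ge a(n-a)\ge\frac53\cdot3^{k-1}\cdot\frac{2n}3\ge3^{k-1}n.
\]

For the upper bound, let $K_1\ge4000$ be a constant for which
Lemma~\ref{lem:linking} holds with $\Delta=2$. Choose an absolute constant
$k_0$ such that, for every $t\ge k_0$, Lemma~\ref{lem:small} holds with $t$ in
place of $k$, we have $e^{200t}\ge K_1$, and
\begin{equation}\label{eq:large}
   (K_1\log^3n)^t\le n^{1/10}\qquad\text{whenever }n>e^{t^{3/2}}.
\end{equation}
The last condition can be met because $n>e^{t^{3/2}}$ implies
$t<(\log n)^{2/3}$. Put $t=\max\{k,k_0\}$.

\begin{claim}\label{claim:induction}
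Let $1\le j\le t$. Every $n$-vertex graph $G$ with
$\ad(G)\ge K_1^je^{200t}$ contains a $j$-nest on at most
$\min\{n^{1/10},(K_1\log^3n)^j\}$ vertices.
\end{claim}

\begin{proof}
We use induction on $j$. If $n\le e^{t^{3/2}}$, take the first $j$ cycles of
the $t$-nest given by Lemma~\ref{lem:small}. Suppose therefore that
$n>e^{t^{3/2}}$. By~\eqref{eq:large}, it is enough to find a $j$-nest on at
most $(K_1\log^3n)^j$ vertices.

For $j=1$, the graph $G$ has a subgraph of minimum degree at least three, and
hence a cycle of length at most $2\log_2n+2$. For $j\ge2$, apply
Lemma~\ref{lem:linking} with $d=K_1^{j-1}e^{200t}$ to obtain a subgraph $F$.
By induction, $F$ contains a $(j-1)$-nest $C_1,\ldots,C_{j-1}$ with
\[
   |C_{j-1}|\le\min\{|F|^{1/10},(K_1\log^3n)^{j-1}\}.
\]
We may thus take $J=C_{j-1}$ in Lemma~\ref{lem:linking}. The resulting paths
form a cycle $C_j$ which extends the nest, and
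$|C_j|\le|C_{j-1}|\cdot K_1\log^3n\le(K_1\log^3n)^j$.
\end{proof}

Set $K=K_1e^{200k_0}$, so that $K^k\ge K_1^ke^{200t}$. By
Claim~\ref{claim:induction} with $j=k$, every $n$-vertex graph of average
degree at least $K^k$ contains a $k$-nest on at most $(K\log^3n)^k$ vertices.
In particular, $f_k(n)\le K^kn$.
\qed

\section{Concluding remarks}\label{sec:conclusion}

Theorem~\ref{thm:main} does not determine the base of the exponential. We know
no construction with a larger base than complete bipartite graphs, and we
expect that there is none.

\begin{conj}
If $n$ is sufficiently large in terms of $k$, then
\[
   f_k(n)=(3+o_k(1))^kn.
\]
\end{conj}

Each application of Lemma~\ref{lem:linking} costs a large constant factor in
the average degree. A proof along our lines would therefore have to add many
cycles for each such loss, as Lemma~\ref{lem:small} does in graphs with few
vertices.

\medskip
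One may also ask for the order of a smallest nest. In a graph of girth
$\gamma$, each cycle of a nest is at least $\gamma-1$ times as long as the
previous one. For fixed $k$ and $d$, there are $n$-vertex graphs of average
degree at least $d$ and girth $\Omega(\log n)$, and in these graphs every
$k$-nest has $\Omega(\log^kn)$ vertices. Our upper bound is $O(\log^{3k}n)$.
The factor three in the exponent comes from the rate of expansion in
Lemma~\ref{lem:KS}, and we believe that it can be removed.

\begin{conj}
For every $k$ there are constants $d$ and $A$ such that every $n$-vertex graph
of average degree at least $d$ contains a $k$-nest on at most $A\log^kn$
vertices.
\end{conj}

\end{document}
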